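\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Pts}{\mathcal{P}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Fr}{\mathfrak{F}}
\newcommand{\Bs}{\mathbf{B}}
\newcommand{\Cs}{\mathbf{C}}
\newcommand{\ALCIO}{\ensuremath{\mathcal{ALCIO}}}
\newcommand{\optc}{\mathit{optc}}
\newcommand{\val}{\mathit{val}}
\newcommand{\abs}{\mathrm{abs}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\MinCSP}{\ensuremath{\mathrm{MinCSP}}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\QP}{\mathrm{QP}}

\title{A Dichotomy for Approximating the Optimal Cost\\ of Inconsistent Weighted Knowledge Bases}
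\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cost-based semantics query an inconsistent weighted knowledge base through its interpretations of low cost. Computing the optimal cost is NP-hard in data complexity already for lightweight description logics. We determine for which ontologies it can be approximated. For every weighted \ALCIO{} TBox, either the optimal cost can be approximated in polynomial time within a factor $2^{O(\sqrt{\log n})}$, or it cannot be approximated within $2^{\log^{1-\varepsilon}n}$ for any $\varepsilon>0$ unless NP has quasi-polynomial algorithms. It is decidable which case applies. The result rests on the same dichotomy for minimum constraint satisfaction problems over all finite domains, where the dividing line is the existence of a near-unanimity polymorphism.
\end{abstract}

\section{Introduction}

In ontology-mediated query answering, data is queried together with background knowledge, usually written in a description logic (DL) \cite{BHLS}. Real data often contradicts the ontology, and classical entailment then returns every answer. Much work therefore evaluates queries over repairs of the knowledge base (KB) \cite{Lembo,BBG}.

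Bienvenu, Bourgaux and Jean \cite{BBJ} proposed a quantitative alternative. Axioms and assertions carry weights, an interpretation pays for each violation, and queries are evaluated over the interpretations whose cost is optimal or within a bound. The optimal cost is the basic quantity of this framework. It measures how inconsistent a KB is, it is the smallest informative bound, and its increase when an answer is asserted can be used to rank candidate answers. However, it is NP-hard to compute in data complexity for $\mathcal{EL}_\bot$ \cite{BBJ}, and even for DL-Lite$_{\mathrm{core}}$ \cite{BM}. These lower bounds concern exact values and particular TBoxes. They do not say what can be achieved for a given ontology, and \cite{BBJ} leaves the design of algorithms as a challenge.

In this paper, we classify all weighted \ALCIO{} TBoxes, with hard and soft axioms, by how well the optimal cost can be approximated. There are only two cases, and they are far apart. Either a polynomial-time algorithm achieves the ratio $2^{O(\sqrt{\log n})}$, which is smaller than every power of $n$, or no ratio $2^{\log^{1-\varepsilon}n}$ is achievable under a standard assumption. The criterion is decidable.

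DL TBoxes can simulate arbitrary constraint satisfaction problems (CSPs) \cite{LW}, so the question leads to a general one. For which finite templates can one approximately minimize the weight of the violated constraints? Khanna, Sudan, Trevisan and Williamson \cite{KSTW} answered this for the two-element domain. To our knowledge, no classification was known for arbitrary finite domains. Our main technical contribution is such a classification, shown in Table~\ref{tab:results}.

The harder half is the algorithm. A linear program assigns a distribution to every variable, and these must be rounded so that all hard constraints hold and values of tiny probability are rarely chosen. Rare values cannot simply be discarded, since the errors accumulate along chains of constraints. We construct the rounding in about $\sqrt{\log n}$ stages. Each stage makes it stable at a much finer scale and loses only a constant factor.

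Section~2 fixes notation, and Section~3 states the results and reduces weighted KBs to CSPs. Sections~4 and~5 prove the upper and lower bounds. Section~6 covers related work, and Section~7 lists open questions.

\begin{table}[t]
\centering
\begin{tabular}{lll}
\toprule
Core of the template & Previous general bound & This paper\\
\midrule
has a near-unanimity polymorphism & ratio $n^{1-\Omega(1)}$, from \cite{DKKMMO} & ratio $2^{O(\sqrt{\log n})}$\\
has none & no constant ratio \cite{DKM} & no ratio $2^{\log^{1-\varepsilon}n}$\\
\bottomrule
\end{tabular}
\caption{Approximability of minimum CSPs over arbitrary finite domains. The lower bounds rely on complexity assumptions. Theorem~\ref{thm:main} gives the same two bounds for weighted \ALCIO{} TBoxes.}
\label{tab:results}
\end{table}

\section{Preliminaries}

\subsubsection*{Syntax and Semantics}
\ALCIO{} concepts are built from concept names, $\top$ and nominals $\{o\}$ using $\neg$, $\sqcap$ and $\exists r.C$, where $r$ is a role name or its inverse. Other connectives are abbreviations. A TBox $\T$ is a finite set of inclusions $C\sqsubseteq D$, and an ABox $\A$ is a finite set of assertions $A(a)$ and $r(a,b)$. Interpretations are as usual \cite{BHLS}, with the weak standard names assumption of \cite{BBJ}. The nominals of $\T$ denote themselves, and $A(a)$ holds in $\I$ if $a\in A^\I$, and likewise for roles. An individual outside the domain thus violates all its assertions.

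\subsubsection*{Costs}
A weighted KB $\K_\omega$ gives each inclusion and assertion a weight in $\mathbb N_{>0}\cup\{\infty\}$. The cost of $\I$ is
\[
\sum_{C\sqsubseteq D\in\T}\omega(C\sqsubseteq D)\,\bigl|(C\sqcap\neg D)^\I\bigr|\;+\sum_{\alpha\in\A,\ \I\not\models\alpha}\omega(\alpha),
\]
and $\optc(\K_\omega)$ is the least cost of an interpretation. We write $\T_\infty$ for the inclusions of infinite weight.

\subsubsection*{Minimum CSPs}
A \emph{template} $\Bs$ is a finite structure with finitely many relations. An instance of $\MinCSP(\Bs)$ is a list of constraints $R(v_1,\dots,v_m)$ with weights in $\mathbb N_{>0}\cup\{\infty\}$. Constraints of infinite weight are \emph{hard}, and the others are \emph{soft}. The goal is to assign elements of $\Bs$ to the variables so as to minimize the total weight of the violated constraints. Homomorphically equivalent templates give the same optimum. Every template is equivalent to its \emph{core}, a template all of whose endomorphisms are automorphisms.

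A \emph{polymorphism} of $\Bs$ is a homomorphism $\Bs^m\to\Bs$. An operation $g$ of arity $k+1\ge3$ is a \emph{near-unanimity} (NU) operation if it returns $a$ whenever at least $k$ of its arguments equal $a$.

\begin{fact}[\cite{Barto,KKMM}]\label{fact:jonsson}
A template has an NU polymorphism iff it has ternary polymorphisms $t_1,\dots,t_m$ such that, for all $a,b$ and $i$,
\[
t_1(a,a,b)=a,\qquad t_i(a,b,a)=a,\qquad t_i(a,b,b)=t_{i+1}(a,a,b)\ \ (i<m),\qquad t_m(a,b,b)=b.
\]
In particular, the existence of an NU polymorphism is decidable.
\end{fact}

\subsubsection*{Absorption}
Let $g$ be an NU operation of arity $k+1$ on a finite set, acting coordinatewise on tuples. We write $\gen S$ for the closure of $S$ under $g$, and $R[S]$ for the image of $S$ under a relation $R$. For closed sets $C\subseteq Y$, we say that $C$ \emph{absorbs} $Y$, written $C\lhd Y$, if $g(y_0,\dots,y_k)\in C$ whenever all $y_i$ are in $Y$ and at most one is outside $C$. Singletons absorb, and so do intersections of absorbing sets. We write $\abs_Y(V)$ for the least absorbing set containing $V$. If a closed relation $R\subseteq Y\times Y'$ projects onto $Y$ and $Y'$, then $C\lhd Y$ implies $R[C]\lhd Y'$. The following property is well known.

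\begin{lemma}\label{lem:helly}
If $C_1,\dots,C_m\lhd Y$ and any at most $k$ of these sets have a common element, then all of them do.
\end{lemma}
\begin{proof}
Use induction on $m>k$. For $1\le i\le k+1$, choose $y_i$ in all the sets except possibly $C_i$. Then $g(y_1,\dots,y_{k+1})$ lies in all of them.
\end{proof}

\section{Approximating the Optimal Cost}

We fix a weighted TBox $\T_\omega$ such that $\T_\infty$ is satisfiable. The input is a weighted ABox with $n$ assertions over the concept and role names of $\T$. Further names can be added to $\T$ through tautologies. We write $\QP$ for $\mathrm{DTIME}(n^{\mathrm{polylog}\,n})$.

\begin{definition}
An \emph{$\alpha$-estimate} of a cost $c$ is a number $v$ with $c\le v\le\alpha\cdot(c+1)$.
\end{definition}

The additive term only matters when $c=0$. Testing whether the optimal cost is $0$ is classical KB consistency, and the term can be dropped whenever that problem is tractable.

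\begin{example}\label{ex:three}
Consider the following TBoxes, with all weights infinite:
\begin{align*}
\T_1&=\{\exists r.A\sqsubseteq A,\ A\sqcap B\sqsubseteq\bot\},\\
\T_2&=\{A\sqcap\exists r.A\sqsubseteq\bot,\ \neg A\sqcap\exists r.\neg A\sqsubseteq\bot\},\\
\T_3&=\{\exists r.A\sqcap\exists s.B\sqsubseteq A,\ A\sqcap C\sqsubseteq\bot\}.
\end{align*}
ABoxes over $\T_1$ express minimum cut problems. Over $\T_2$, they express the problem of deleting edges to make a graph bipartite. Over $\T_3$, giving up one assertion $B(\ell)$ can block the propagation of $A$ at many unrelated places. This yields minimum label cut, which is very hard to approximate \cite{ZCTZ}.
\end{example}

\subsubsection*{Templates of a TBox}
We adapt the usual translation of TBoxes into templates \cite{LW,BCLW}. Let $O$ be the set of nominals of $\T$. The \emph{type} of an element is the set of subconcepts of $\T$ that it satisfies. A \emph{frame} is the set of types realized in some model of $\T_\infty$. There are finitely many frames, and they can be computed. In a frame, each $o\in O$ has its own type $\tau_o$. A pair $(\tau,\tau')$ is \emph{$r$-compatible} if $C\in\tau'$ implies $\exists r.C\in\tau$ and $C\in\tau$ implies $\exists r^-.C\in\tau'$, whenever these restrictions are subconcepts of $\T$.

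\begin{definition}
The template $\Bs_\Fr$ of a frame $\Fr$ consists of the types in $\Fr$ other than the $\tau_o$, and one extra element $*$, which stands for absence from the domain. Its relations are:
\begin{itemize}
\item for each concept name $A$, the types containing $A$;
\item for each role name $r$, the $r$-compatible pairs;
\item for each $r$ and $o\in O$, the types $\tau$ such that $(\tau,\tau_o)$ is $r$-compatible, and those such that $(\tau_o,\tau)$ is;
\item the set $G$ consisting of $*$ and the types that violate no inclusion of $\T$.
\end{itemize}
We let $\Sigma_\Fr$ contain the assertions $A(o)$ with $A\in\tau_o$ and $r(o,o')$ with $(\tau_o,\tau_{o'})$ $r$-compatible.
\end{definition}

A weighted ABox gives an instance of $\MinCSP(\Bs_\Fr)$. Its variables are the individuals outside $O$. Each assertion mentioning one of them becomes a constraint of the same weight, and each variable $a$ receives the constraint $G(a)$ with weight~$1$. Let $\val_\Fr(\A)$ be the optimum of this instance plus the weight of the assertions over $O$ that are not in $\Sigma_\Fr$. Put $\val(\A)=\min_\Fr\val_\Fr(\A)$.

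\begin{lemma}\label{lem:template}
There is a constant $c$, depending only on $\T_\omega$, with $\val(\A)\le\optc(\K_\omega)\le c\,(\val(\A)+1)$. An assignment of value $v$ can be turned in polynomial time into an interpretation of cost at most $c(v+1)$.
\end{lemma}
\begin{proof}
An interpretation of finite cost determines a frame. Assign to each individual its type, or $*$ if it is outside the domain. Every violated constraint is then paid for by a violated assertion or by a violation of an inclusion at that individual.

Conversely, take a frame $\Fr$ and an assignment of finite value. Build an interpretation with one element for each type of $\Fr$, using $o$ for $\tau_o$, and add the individuals not assigned $*$, each with its assigned type. Interpret concept names according to the types, and each $r$ by all $r$-compatible pairs. By induction on concepts, every element has its intended type. So $\T_\infty$ holds, and assertions are violated exactly as the assignment prescribes. The other inclusions are violated only at the $|\Fr|$ initial elements and at individuals assigned a value outside $G$.
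\end{proof}

Write $\Fr\preceq\Fr'$ if $\Sigma_\Fr\subseteq\Sigma_{\Fr'}$ and $\Bs_\Fr$ maps homomorphically to $\Bs_{\Fr'}$. Then $\val_{\Fr'}\le\val_\Fr$, so only frames that are maximal in this preorder matter.

\begin{definition}
$\T_\omega$ is \emph{near-unanimous} if the core of $\Bs_\Fr$ has an NU polymorphism for every maximal frame $\Fr$.
\end{definition}

This property is decidable by Fact~\ref{fact:jonsson}. The TBoxes $\T_1$ and $\T_2$ of Example~\ref{ex:three} have it. Their types and relations are described by two-literal clauses, which are preserved by coordinatewise majority.

\subsubsection*{Main Results}

\begin{theorem}\label{thm:main}
Let $\T_\omega$ be a weighted \ALCIO{} TBox with $\T_\infty$ satisfiable.
\begin{enumerate}
\item If $\T_\omega$ is near-unanimous, then a $2^{O(\sqrt{\log n})}$-estimate of the optimal cost can be computed in polynomial time, even with binary weights. A randomized polynomial-time algorithm finds an interpretation whose expected cost is such an estimate.
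\item Otherwise, for every $\varepsilon>0$, no polynomial-time algorithm computes a $2^{\log^{1-\varepsilon}n}$-estimate unless $\NP\subseteq\QP$. This holds even with unary weights.
\end{enumerate}
It is decidable which case applies.
\end{theorem}

\begin{theorem}\label{thm:csp}
Let $\Bs$ be any finite template, and let $n$ denote the number of constraints.
\begin{enumerate}
\item If the core of $\Bs$ has an NU polymorphism, then the optimum of $\MinCSP(\Bs)$ can be approximated within a factor $2^{O(\sqrt{\log n})}$ in polynomial time. A randomized polynomial-time algorithm finds an assignment with this ratio in expectation.
\item Otherwise, for every $\varepsilon>0$, it cannot be approximated within $2^{\log^{1-\varepsilon}n}$ in polynomial time unless $\NP\subseteq\QP$.
\end{enumerate}
\end{theorem}

Part~1 of Theorem~\ref{thm:main} follows from Lemma~\ref{lem:template} by applying part~1 of Theorem~\ref{thm:csp} to each maximal frame. It also gives an approximate ranking of possible answers.

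\begin{corollary}
Let $\T_\omega$ be near-unanimous, and let $q$ be a fixed Boolean conjunctive query over its signature. A $2^{O(\sqrt{\log n})}$-estimate of the least cost of an interpretation satisfying $q$ can be computed in polynomial time.
\end{corollary}
\begin{proof}
As in \cite{BBJ}, map the variables of $q$ in all possible ways to individuals of the KB and of $q$, or to $|q|$ fresh individuals. Add the resulting atoms as assertions of infinite weight. The required cost is the least optimal cost of these polynomially many KBs.
\end{proof}

\section{Upper Bounds}

We prove part~1 of Theorem~\ref{thm:csp}. In Sections~4.1--4.3 we fix a finite set $X$ and an NU operation $g$ of arity $k+1$ on it. All implicit constants depend only on $X$ and $g$.

\subsection{Points and Roundings}

A point records what a relaxation says about one variable. One may think of $\psi(A)$ below as the probability of taking a value in $A$, although $\psi$ need not be additive.

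\begin{definition}
A \emph{point} is a pair $\pi=(P,\psi)$. Its \emph{support} $P\subseteq X$ is nonempty, and its \emph{potential} $\psi\colon2^P\to\mathbb R$ is monotone with $\psi(\emptyset)=0$. The point is \emph{generic} if $\psi$ is injective, and then $<_\pi$ denotes the induced linear order on $2^P$.

A \emph{weak link} from $(P,\psi)$ to $(P',\psi')$ is a relation $R\subseteq P\times P'$ that projects onto $P$ and $P'$ and satisfies
\[
\psi(A)\le\psi'(R[A])\qquad\text{for all }A\subseteq P,
\]
together with the symmetric condition for $R^{-1}$. It is a \emph{link} if equality holds only when $R^{-1}[R[A]]=A$, and symmetrically for $R^{-1}$.
\end{definition}

Let $\Pts$ be a set of generic points. A \emph{rounding} of $\Pts$ is a map $f$ with $f(\pi)\in\gen P$ such that $(f(\pi),f(\pi'))\in\gen R$ for every link $R$ from $\pi\in\Pts$ to $\pi'\in\Pts$. A family of sets $C(\pi)\subseteq\gen P$ is \emph{arc consistent} if $C(\pi')\subseteq\gen R[C(\pi)]$ for all such links.

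The first lemma selects values from an arc consistent family using only the order of the potentials. Its first three steps follow the method of weak Prague instances \cite{BK,Kozik}, and the last is a canonization argument as in \cite{KKOT}.

\begin{lemma}\label{lem:select}
There is a function $F$, depending only on $g$, with the following property. For every set $\Pts$ of generic points and every arc consistent family of nonempty sets $C(\pi)\lhd\gen P$, the map $\pi\mapsto F(P,C(\pi),<_\pi)$ is a rounding of $\Pts$ that takes its values in the sets $C(\pi)$.
\end{lemma}
\begin{proof}
A \emph{vertex} $x$ consists of a generic point $(P_x,\psi_x)$ and a nonempty set $C_x\lhd\gen{P_x}$. An \emph{edge} from $x$ to $y$ is a link $R$ such that $\gen R\cap(C_x\times C_y)$ projects onto $C_x$ and $C_y$. We first show that every finite set of vertices has a \emph{solution}, that is, values $a_x\in C_x$ with $(a_x,a_y)\in\gen R$ for all edges.

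Choose a minimal family of nonempty sets $E_x\subseteq C_x$ with $E_x\lhd\gen{P_x}$ such that $\gen R\cap(E_x\times E_y)$ projects onto $E_x$ and $E_y$ for every edge. It suffices to show that all $E_x$ are singletons.

\emph{Step 1.} Fix a closed walk with vertices $x_0,\dots,x_{\ell-1}$ and edges $R_0,\dots,R_{\ell-1}$, indexed modulo~$\ell$. Let $H_0$ be the digraph on the pairs $(i,a)$ with $a\in P_{x_i}$, with an arc $(i,a)\to(i+1,b)$ when $(a,b)\in R_i$. Define $H$ in the same way from $\gen{P_{x_i}}$ and $\gen{R_i}$. Say that one pair \emph{leads to} another if there are walks from the first to the second of all sufficiently large lengths in the appropriate residue class modulo $\ell$. We claim that in $H$:
\begin{itemize}
\item[(a)] $(i,a)$ leads to $(i',a)$ whenever $x_i=x_{i'}$;
\item[(b)] the head of every arc leads to its tail.
\end{itemize}
First consider $H_0$. Let $A_m\subseteq P_{x_{i+m}}$ be the set of values reached from $(i,a)$ in exactly $m$ steps. The potentials of the $A_m$ are nondecreasing, hence eventually constant. By genericity, for large $m$ the set $A_m$ depends only on the vertex $x_{i+m}$, and we call it $A(x_{i+m})$. These sets have equal potentials, so the definition of a link gives $R_j^{-1}[A(x_{j+1})]=A(x_j)$ for all $j$. Descending induction gives $A_m\subseteq A(x_{i+m})$ for all $m\ge0$. Hence $a\in A(x_i)$, and all predecessors of $(i,a)$ have values in $A(x_{i-1})$. This proves (a) and (b) in $H_0$. Every value or arc of $H$ is obtained by applying a term in $g$ to values or arcs of $H_0$. Applying that term to walks of a common length proves (a) and (b) in $H$.

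\emph{Step 2.} Let $H_E$ be the subgraph of $H$ induced by the sets $E_{x_i}$. We show that it has a walk from $(i,a)$ to $(i',a)$ whenever $x_i=x_{i'}$ and $a\in E_{x_i}$. Every pair in $H_E$ has a successor and a predecessor. So there are pairs $(0,c)$ and $(0,b)$, both on cycles of $H_E$, such that in $H_E$ the pair $(i,a)$ reaches $(0,c)$, and $(0,b)$ reaches $(i',a)$. By (a) and (b), $(0,c)$ leads to $(0,b)$ in $H$.

We can therefore choose three walks of the same length: closed walks at $(0,b)$ and at $(0,c)$ in $H_E$, and a walk from $(0,c)$ to $(0,b)$ in $H$. For $0\le m\le k$, apply $g$ to $m$ copies of the first walk, one copy of the third, and $k-m$ copies of the second. By absorption the result lies in $H_E$. It runs from $g(b^m,c^{k+1-m})$ to $g(b^{m+1},c^{k-m})$, where exponents denote repeated arguments. Concatenating these walks connects $(0,c)$ to $(0,b)$ in $H_E$, as required.

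\emph{Step 3.} Suppose some $E_x$ is not a singleton. Consider the pairs $(x,S)$ with $\emptyset\ne S\subsetneq E_x$ and $S\lhd\gen{P_x}$. For an edge $R$ from $x$ to $y$, the set $S'=\gen R[S]\cap E_y$ is nonempty and absorbing. Draw an arc from $(x,S)$ to $(y,S')$ if $S'\ne E_y$. Take a strongly connected component with no outgoing arc.

Suppose it contains $(x,S)$ and $(x,S')$. Apply Step~2 to a closed walk that carries $S$ to $S'$ and back. Each $a\in S$ then reaches itself at the position of $S'$, so $S\subseteq S'$, and by symmetry $S=S'$. We may thus replace $E_x$ by $S$ for every $(x,S)$ in the component. Along any edge, the image of such a set is either the whole of $E_y$ or the set chosen at $y$. So the projection property is retained, which contradicts minimality.

\emph{Step 4.} The \emph{kind} of a vertex is the triple $(P,C,<)$. There are finitely many kinds. An edge involves at most $N_0=2^{|X|+1}$ positive potential values, and it remains an edge if they are replaced by other positive numbers in the same order. Take a solution for all vertices with potentials in $\{0,\dots,N\}$. A vertex is determined by its kind and its set of positive potential values. Colour each subset of $\{1,\dots,N\}$ of size at most $N_0$ by the values that the solution gives to the vertices of each kind with this set. For large $N$, Ramsey's theorem gives $N_0$ numbers among which the colour depends only on the size of the subset. Let $F$ assign to each kind the corresponding value. Every edge has a copy that uses only these numbers, so $F$ respects every edge.
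\end{proof}

\subsection{Perturbing Points}

We next define small perturbations of a point, which may discard rare values. The numbers $d$ and $e$ are always nonnegative integers.

\begin{definition}
A point $(P',\psi')$ is a \emph{$d$-minor} of $(P,\psi)$ if $P'\subseteq P$ and, for all $A\subseteq P'$,
\[
\psi\bigl(A\cup(P\setminus P')\bigr)-d\;\le\;\psi'(A)\;\le\;\psi(A)+d .
\]
A point $(P,\psi)$ is \emph{$e$-regular} if, for all $A,B\subseteq P$ and all integers $t\ge\psi(B)$, we have $\psi(A\cup B)\le\psi(A)+\lceil3t/2\rceil+e$.
\end{definition}

Note that a $d$-minor satisfies $\psi(P\setminus P')\le d$, and $|\psi'(A)-\psi(A)|\le d$ for $A\subseteq P'$.

\begin{lemma}\label{lem:minor}
Let $\pi'$ be a $d$-minor of $\pi$.
\begin{enumerate}
\item[(i)] Every $d'$-minor of $\pi'$ is a $(d+d')$-minor of $\pi$.
\item[(ii)] Every $d'$-minor of $\pi$ with support in $P'$ is a $(d+d')$-minor of $\pi'$.
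\item[(iii)] If $\pi$ is $e$-regular, then $\pi'$ is $(e+4d)$-regular.
\item[(iv)] If $\pi$ is $e$-regular, $t>2e$ is an integer and $\psi(B)\le t$, then $\psi(A\cup B)\le\psi(A)+2t$ for all $A$. If also $B\ne P$, the restriction of $\pi$ to $P\setminus B$ is a $2t$-minor of $\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows by chaining the inequalities. For (ii), let $(P'',\psi'')$ be the minor and $A\subseteq P''$. Then $\psi''(A)\le\psi(A)+d'\le\psi'(A)+d+d'$, and
\[
\psi''(A)\ge\psi\bigl(A\cup(P'\setminus P'')\bigr)-d'\ge\psi'\bigl(A\cup(P'\setminus P'')\bigr)-d-d'.
\]
For (iii), $\psi'(B)\le t$ implies $\psi(B)\le t+d$, so $\psi'(A\cup B)\le\psi'(A)+\lceil3(t+d)/2\rceil+e+2d$. Now use $\lceil3d/2\rceil\le2d$. Part (iv) holds because $\lceil3t/2\rceil+e\le2t$.
\end{proof}

A \emph{tree} is a finite rooted tree whose nodes are labelled by points and whose edges are labelled by weak links between them. A $d$-minor of a tree replaces each point by a $d$-minor, and each weak link by a subset of it that is a weak link between the new points. The next lemma says that a perturbation spreads through a tree without growing.

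\begin{lemma}\label{lem:lift}
If all points of a tree are $e$-regular and $d>2e$, then every $d$-minor of the point at one node extends to a $d$-minor of the tree.
\end{lemma}
\begin{proof}
It suffices to cross one edge $R$ from $(P_1,\psi_1)$ to $(P_2,\psi_2)$, given a $d$-minor $(P_1',\psi_1')$. Put $P_2'=R[P_1']$ and $N_i=P_i\setminus P_i'$. Since $R^{-1}[N_2]\subseteq N_1$, we have $\psi_2(N_2)\le\psi_1(N_1)\le d$. For $B\subseteq P_2'$ define
\[
\psi_2'(B)=\max\Bigl(\psi_2(B\cup N_2)-d,\ \max\{\psi_1'(A):A\subseteq P_1',\ R[A]\subseteq B\}\Bigr).
\]
This function is monotone and vanishes at $\emptyset$. The first argument of the maximum is at most $\psi_2(B)+d$ by Lemma~\ref{lem:minor}(iv). So is the second, as $\psi_1'(A)\le\psi_1(A)+d\le\psi_2(R[A])+d$. Hence $(P_2',\psi_2')$ is a $d$-minor.

It remains to check that $R\cap(P_1'\times P_2')$ is a weak link. The forward inequality holds by definition. For the backward one, let $A_0=R^{-1}[B]\cap P_1'$. Every $A$ in the inner maximum is contained in $A_0$. Moreover, $\psi_2(B\cup N_2)-d\le\psi_1(A_0\cup N_1)-d\le\psi_1'(A_0)$. Thus $\psi_2'(B)\le\psi_1'(A_0)$.
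\end{proof}

\begin{lemma}\label{lem:generic}
Every tree has a $1$-minor in which all points are generic and all edges are links. If the point at the root is generic, it can be left unchanged.
\end{lemma}
\begin{proof}
Consider all ways of choosing a value in the support of each node so that the relations on the edges hold. Every pair in one of these relations extends to such a choice. Give the choices positive weights with distinct subset sums. To the potential of a set $A$ at a node, add $\eta$ times the total weight of the choices whose value there is in $A$. For small $\eta>0$ all points become generic. The added term increases strictly from $A$ to $R[A]$ unless $R^{-1}[R[A]]=A$, so all edges become links.

If the root was generic, its order is unchanged for small $\eta$. Apply to all potentials an increasing bijection of $\mathbb R$ that restores the values at the root and moves every number by $O(\eta)$, with a constant depending on the tree. This preserves genericity and links.
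\end{proof}

\subsection{Stable Roundings}

Let $n$ be sufficiently large, and put
\[
J=\bigl\lceil\sqrt{\log_2n}\,\bigr\rceil,\qquad\rho=2^J,\qquad s_j=\rho^{J-j}\ \ (j\in\mathbb Z),\qquad M=s_0 .
\]
Then $n\le M\le n^{O(1)}$. For $1\le j\le J$, let $\Pts_j$ be the set of generic $10s_j$-regular points with $|\psi(P)-5M|\le M+4s_j$. By Lemma~\ref{lem:minor}(iii), every generic $2s_j$-minor of a point of $\Pts_{j+1}$ belongs to $\Pts_j$.

Given integers $\theta_j\in[s_j,2s_j)$ for $1\le j<J$, we define roundings $f_j$ of $\Pts_j$. We start with $f_1(\pi)=F(P,\gen P,<_\pi)$. Suppose $f_j$ is defined. For any point $\pi$, let
\[
V_j(\pi,B,d)=\{f_j(\pi'):\pi'\in\Pts_j\text{ is a $d$-minor of $\pi$ with support in }B\}.
\]
For $\pi\in\Pts_{j+1}$, let
\[
K_j(\pi)=\{a\in P:\psi(\{a\})>100s_{j+1}\},\qquad
L_j(\pi)=\abs_{\gen P}\bigl(V_j(\pi,K_j(\pi),\theta_j)\bigr).
\]
Thus we discard the rare values of $\pi$ and collect what $f_j$ returns nearby. Let $C_j$ be the largest arc consistent family on $\Pts_{j+1}$ with $C_j(\pi)\subseteq L_j(\pi)$, and set
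\[
f_{j+1}(\pi)=F(P,C_j(\pi),<_\pi).
\]
By Lemma~\ref{lem:select} and the next lemma, $f_{j+1}$ is a rounding. The next lemma also shows that enforcing arc consistency has no more effect than a slight decrease of $\theta_j$.

\begin{lemma}\label{lem:closure}
There is an integer constant $\kappa\ge100$ such that, for every $\pi\in\Pts_{j+1}$, the set $C_j(\pi)$ is nonempty and absorbs $\gen P$, and
\[
V_j\bigl(\pi,\ \{a\in P:\psi(\{a\})>\kappa s_{j+1}\},\ \theta_j-3\kappa s_{j+1}\bigr)\subseteq C_j(\pi).
\]
\end{lemma}
\begin{proof}
Write $s=s_{j+1}$, and consider trees whose points are in $\Pts_{j+1}$ and whose edges are links. A \emph{realization} assigns to each node an element of the closure of its support, so that the closures of all links are respected. The realizations form a closed set that projects onto each of these closures. A realization is \emph{good at} a node with point $\pi'$ if its value there is in $L_j(\pi')$. The realizations that are good at a given node form an absorbing subset, as do those with a given value at the root.

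As usual for arc consistency, $a\in C_j(\pi)$ iff every tree with root $\pi$ has a realization that has root value $a$ and is good at all nodes. Since $X$ is finite and trees can be joined at their roots, a single tree determines $C_j(\pi)$. Hence $C_j(\pi)\lhd\gen P$. By Lemma~\ref{lem:helly}, it remains to find, for any tree and any at most $k$ marked nodes, a realization that is good at the marked nodes. For the inclusion, its root value must also be a prescribed element of the left-hand side.

We first construct a $\kappa s$-minor of the tree in which each marked node $u$ has its support in $K_j(\pi_u)$, where $\pi_u=(P_u,\psi_u)$ is its original point. We treat the marked nodes one at a time. Suppose we have a $d$-minor of the tree with $20s<d=O(s)$, initially the tree itself, and let $P_u'$ be the current support at the next marked node. Repeated use of Lemma~\ref{lem:minor}(iv) gives
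\[
\psi_u\bigl(P_u\setminus(P_u'\cap K_j(\pi_u))\bigr)\le200|X|s+2d=O(s),
\]
which is less than $\psi_u(P_u)$. By parts (iv) and (ii) of that lemma, the restriction of $\pi_u$ to $P'_u\cap K_j(\pi_u)$ is a $d'$-minor of the current point for some $d'=O(s)$. We may take $d'>2(10s+4d)$. By part (iii) and Lemma~\ref{lem:lift}, it extends to a $d'$-minor of the current tree. Supports only shrink, so after at most $k$ steps we have the desired $\kappa s$-minor, for a suitable constant $\kappa$.

For nonemptiness, apply Lemma~\ref{lem:generic} and then $f_j$. All resulting points are generic $\theta_j$-minors of the original ones, so they lie in $\Pts_j$. We obtain a realization of the original tree that is good at the marked nodes.

For the inclusion, let the prescribed value be $f_j(\pi^*)$, where $\pi^*\in\Pts_j$ is a $(\theta_j-3\kappa s)$-minor of $\pi$ with support in $\{a:\psi(\{a\})>\kappa s\}$. No $\kappa s$-minor discards such a value. By Lemma~\ref{lem:minor}(ii), $\pi^*$ is therefore a $(\theta_j-2\kappa s)$-minor of the current root. Extend it to the tree by Lemma~\ref{lem:lift}, which applies because $\theta_j\ge\rho s$ and $\rho$ is large. Then use Lemma~\ref{lem:generic}, leaving the root unchanged. Again all points are generic $\theta_j$-minors of the original ones, and $f_j$ gives the required realization.
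\end{proof}

\begin{lemma}\label{lem:compute}
Given $\theta_1,\dots,\theta_{J-1}$, the rounding $f_J$ can be evaluated in time polynomial in $n$ and in the size of its argument.
\end{lemma}
\begin{proof}
Consider the increasing bijections $h$ of $\mathbb R$ with $h(0)=0$ and $h(x+1)=h(x)+1$. They act on points through their potentials. All our definitions compare potentials up to integer offsets, so by induction $V_j$, $C_j$ and $f_j$ are invariant. As with the regions of timed automata \cite{AD}, the orbit of a point or a pair of points is determined by the supports, the integer parts of the potentials, and the order of their fractional parts, including which are zero.

All potentials involved are $O(M)$, so there are $M^{O(1)}$ orbits. Each has a representative with potentials in $\frac1q\mathbb Z$, where $q=2^{|X|+1}$. We tabulate $f_1,\dots,f_J$ on orbits. The sets $L_j$ are found by enumerating pairs of representatives, and $C_j$ is found by repeatedly deleting values that violate arc consistency.
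\end{proof}

\subsection{The Algorithm}

We may assume that $\Bs$ is a core with domain $D$ and an NU polymorphism $g$. By repeating coordinates, we may assume that all relations have the same arity $\nu$. Let $X=D^\nu$, identify $a\in D$ with $(a,\dots,a)$, and regard the projections $\mathrm{pr}_i$ as maps $X\to X$. Instances with a bounded number of constraints are solved by brute force.

\subsubsection*{The Relaxation}
The \emph{nodes} of an instance are its variables and its constraints. An \emph{event} is a pair $(u,A)$ of a node and a set $A\subseteq X$. The linear program has a measure $\mu_u$ on $X$ of total mass $M$ for each node $u$, and a pseudometric $\delta$ on the events. It requires the following.
\begin{itemize}
\item The measure of a variable is supported on $D$, and the measure of a hard constraint is supported on its relation.
\item $\delta((u,A),(u,A'))=\mu_u(A\triangle A')$.
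\item If $v$ is the $i$th variable of the constraint $c$, then $\mu_v(A)=\mu_c(\mathrm{pr}_i^{-1}A)$, and the events $(v,A)$ and $(c,\mathrm{pr}_i^{-1}A)$ are at distance $0$.
\end{itemize}
For a soft constraint $c$ with relation $R_c$ and weight $w_c$, put $x_c=\mu_c(X\setminus R_c)/M$. The program minimizes $\sum_cw_cx_c$. Every assignment satisfying the hard constraints gives a solution with the same cost: use point masses, and put two events at distance $M$ or $0$ according to whether their truth values differ.

\subsubsection*{Random Potentials}
We use the standard padded partitions \cite{Bartal,FRT}. Given a pseudometric on $N$ points and $\Delta>0$, one can sample in polynomial time a partition into sets of diameter at most $\Delta$, such that any given ball of radius $s$ is split with probability $O(s\log N/\Delta)$.

For each $1\le j<J$, independently sample such a partition of the events with $\Delta=s_{j-2}$. For each part $S$, choose $\lambda_S$ uniformly in $\{1,\dots,s_j\}$. For an event $z\in S$, let
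\[
\varphi_j(z)=\min\bigl(\lambda_S,\ \tfrac1J\min_{y\notin S}\delta(z,y)\bigr).
\]
This function is $\frac1J$-Lipschitz and takes values in $[0,s_j]$. Let $P_u$ be the support of $\mu_u$. For $1\le j\le J+1$, define the point $\pi_u^j=(P_u,\psi_u^j)$ by
\[
\psi_u^j(A)=5\mu_u(A)+\sum_{i<j}\bigl(\varphi_i(u,A)-\varphi_i(u,\emptyset)\bigr).
\]
Here the last function $\varphi_J$ only breaks ties. Number the events $y_1,y_2,\dots$ and put $\varphi_J(z)=\sum_i\eta^i\delta(z,y_i)$, with a rational $\eta>0$ small enough that $\varphi_J$ is $\frac1J$-Lipschitz and at most $s_J=1$. For distinct $A,A'\subseteq P_u$, the difference $\psi_u^{J+1}(A)-\psi_u^{J+1}(A')$ is a nonconstant polynomial in $\eta$. So we can choose $\eta$ in polynomial time to make all the points $\pi_u:=\pi_u^{J+1}$ generic.

The Lipschitz bounds give, for disjoint $A,B\subseteq P_u$,
\begin{equation}\label{eq:increment}
4\mu_u(B)\le\psi_u^j(A\cup B)-\psi_u^j(A)\le6\mu_u(B).
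\end{equation}
Hence $\pi_u$ is $0$-regular and belongs to $\Pts_J$. Let $v$ be the $i$th variable of $c$. A subset of $P_v$ has the same potential as its preimage in $P_c$, so by \eqref{eq:increment} the graph of $\mathrm{pr}_i$ on $P_c$ is a link from $\pi_c$ to $\pi_v$.

The algorithm chooses the $\theta_j$ uniformly and independently, and assigns $f_J(\pi_v)$ to each variable~$v$. Since $f_J$ is a rounding and the graph of $\mathrm{pr}_i$ is closed under $g$, the tuple assigned to a constraint $c$ is $f_J(\pi_c)\in\gen{P_c}$. In particular, all hard constraints are satisfied.

\begin{lemma}\label{lem:violate}
A soft constraint $c$ is violated with probability at most $2^{O(J)}(x_c+1/n)$.
\end{lemma}
\begin{proof}
We omit the subscript $c$ from points and measures. Let $B_j=\{a:\mu(\{a\})>s_{j+1}\}$. Let $\Nb_j^+$ be the set of $6s_j$-minors of $\pi^j$ that lie in $\Pts_j$, and let $\Nb_j$ consist of those with support in $B_j$. Call $c$ \emph{settled at level $j$} if $|f_j(\Nb_j)|\le1$. This event depends only on the $\theta_i$ and $\varphi_i$ with $i<j$.

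\emph{Settled constraints stay settled.} Let $j<J$ and $\pi'\in\Nb_{j+1}^+$. By \eqref{eq:increment}, $K_j(\pi')\subseteq B_j$. Since $\pi^{j+1}$ is an $s_j$-minor of $\pi^j$, every $\theta_j$-minor of $\pi'$ is a $6s_j$-minor of $\pi^j$. Hence
\[
V_j(\pi',K_j(\pi'),\theta_j)\subseteq f_j(\Nb_j).
\]
If $c$ is settled at level $j$, the left-hand side has at most one element and so equals $L_j(\pi')$. Thus $f_{j+1}(\Nb_{j+1}^+)\subseteq f_j(\Nb_j)$, and $c$ is settled at level $j+1$. As $\pi\in\Nb_J^+$, induction gives
\begin{equation}\label{eq:settled}
f_J(\pi)\in f_j(\Nb_j)\subseteq\gen{B_j}\qquad\text{if $c$ is settled at a level }j<J.
\end{equation}

\emph{Most levels settle $c$.} Call $j$ \emph{critical} if $s_{j+2}<\mu(\{a\})\le s_{j-2}$ for some $a$. At most $4|X|$ levels are critical. Let $j<J$ be noncritical, and condition on all $\theta_i$ and $\varphi_i$ with $i<j$. We show that $c$ is unsettled at level $j+1$ with probability $O(1/\rho)$.

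Write $s=s_{j+1}$ and $B=B_{j+1}$. All values in $B$ have mass greater than $s_{j-2}$. So every $\pi'\in\Nb_{j+1}$ has support exactly $B$, and gives all singletons potential greater than $\kappa s$. Since $f_{j+1}(\pi')=F(B,C_j(\pi'),<_{\pi'})$, it suffices to show that the last two arguments are likely to be independent of $\pi'\in\Nb_{j+1}$.

For the second argument, write $V(d)=V_j(\pi^{j+1},B,d)$. Lemma~\ref{lem:closure} and Lemma~\ref{lem:minor}(i),(ii) give
\[
V\bigl(\theta_j-(3\kappa+6)s\bigr)\subseteq C_j(\pi')\subseteq\abs_{\gen B}\bigl(V(\theta_j+6s)\bigr).
\]
The function $V$ does not depend on $\theta_j$. It is monotone in $d$, so it increases at most $|X|$ times. Its values at the two arguments above therefore differ with probability at most $|X|(3\kappa+12)s/s_j=O(1/\rho)$. If they agree, then $C_j(\pi')$, being absorbing, equals $\abs_{\gen B}(V(\theta_j))$ for all $\pi'$.

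For the third argument, take distinct $A,A'\subseteq B$. The corresponding events are at distance greater than $s_{j-2}$, so they lie in different parts of the $j$th partition. The ball of radius $Js_j$ around $(c,A)$ is split with probability $O(J\log n/\rho^2)=O(1/\rho)$. If it is not split, then $\varphi_j(c,A)$ is uniform in $\{1,\dots,s_j\}$ and independent of $\varphi_j(c,A')$. Hence $|\psi^{j+1}(A)-\psi^{j+1}(A')|\le12s$ with probability $O(1/\rho)$. If this happens for no pair, all $\pi'\in\Nb_{j+1}$ induce the same order.

\emph{Combining the levels.} It follows that $c$ is unsettled at level $j$ with probability at most $2^{O(J)}\rho^{4|X|+1-j}=2^{O(J)}\rho^{-j}$. The lemma is trivial if $x_c>\rho^{-2}$. Otherwise, let $j\le J-1$ be largest with $x_c\le\rho^{-j-1}$. Then $B_j\subseteq R_c$, so by \eqref{eq:settled} the constraint is satisfied if it is settled at level $j$. By the choice of $j$, we have $\rho^{-j}\le\rho^2(x_c+\rho^{-J})$, and $\rho^{-J}\le1/n$.
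\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:csp}, part 1]
Let $w$ range over $0$ and the finite weights. Make all constraints heavier than $w$ hard, and let $\mathrm{LP}_w$ be the optimum of the relaxation, or $\infty$ if it is infeasible. By Lemma~\ref{lem:violate}, rounding gives an assignment of expected cost at most $\alpha(\mathrm{LP}_w+w)$, where $\alpha=2^{O(J)}$. If the true optimum $\mathrm{OPT}$ is finite and $w$ is the largest weight violated by an optimal assignment, or $0$ if none is violated, then $\mathrm{LP}_w+w\le2\,\mathrm{OPT}$. Hence $\alpha\min_w(\mathrm{LP}_w+w)$ lies between $\mathrm{OPT}$ and $2\alpha\,\mathrm{OPT}$, and it is computed deterministically. Rounding for the best $w$ takes polynomial time by Lemma~\ref{lem:compute}.
\end{proof}

\section{Lower Bounds}

We show that every template without near-unanimity can express a label cut problem, as $\T_3$ does in Example~\ref{ex:three}.

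A \emph{label cover} instance consists of a regular bipartite graph $(U,V,E)$ with $|U|=|V|$, a label set $\Lambda$, and maps $h_e\colon\Lambda\to\Lambda$ for $e\in E$. A labelling $\ell$ satisfies $e=(u,v)$ if $h_e(\ell(u))=\ell(v)$. The following is a standard consequence of the PCP theorem and parallel repetition.

\begin{fact}[\cite{ALMSS,Raz}]\label{fact:lc}
Let $\varepsilon>0$. Unless $\NP\subseteq\QP$, no polynomial-time algorithm distinguishes instances of size $n$ in which all edges can be satisfied from those in which at most a fraction $2^{-\log^{1-\varepsilon}n}$ can be satisfied.
\end{fact}

Let $\Cs$ be a core. A \emph{probe instance} is a set $H$ of hard constraints over $\Cs$ that includes a copy of $\Cs$ on variables $x_a$, together with a set $Z$ of other variables, called \emph{probes}. Each probe $z$ has a target value $b_z$. A \emph{solution} satisfies $H$ and maps each $x_a$ to $a$. It \emph{misses} $z$ if its value at $z$ is not $b_z$.

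\begin{lemma}\label{lem:probe}
Suppose $\Cs$ has no NU polymorphism, and let $\varepsilon>0$ and $\gamma=\lceil2^{\log^{1-\varepsilon}n}\rceil$. Unless $\NP\subseteq\QP$, no polynomial-time algorithm, given a probe instance of size $n$ and an integer $1\le N\le n$, distinguishes the case where some solution misses at most $N$ probes from the case where every solution misses more than $\gamma N$.
\end{lemma}
\begin{proof}
From a label cover instance, we build a digraph with a source $s$ and a sink $t$. Its arcs are labelled by \emph{switches} $(w,\sigma)\in(U\cup V)\times\Lambda$. For each edge $e=(u,v)$, connect $s$ to $t$ by a chain of blocks, one for each $\tau\in h_e(\Lambda)$. The block for $\tau$ consists of two parallel routes. One is a single arc with switch $(v,\tau)$. The other is a path with one arc for each $\sigma\in h_e^{-1}(\tau)$, with switch $(u,\sigma)$.

For each pair $a\ne b$ in $\Cs$, introduce a variable $y_{ab}$ for every vertex $y$ of the digraph, and a probe $z_{ab}$ with target $a$ for every switch $z$. Identify $s_{ab}$ with $x_a$ and $t_{ab}$ with $x_b$. For each arc from $y$ to $y'$ with switch $z$, add a copy of $\Cs^3$ as hard constraints. In this copy, use
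\[
x_a\text{ for }(a,a,a),\qquad z_{ab}\text{ for }(a,b,a),\qquad y_{ab}\text{ for }(a,a,b),\qquad y'_{ab}\text{ for }(a,b,b),
\]
and fresh variables for the other triples. A solution thus gives a ternary polymorphism for every arc. Call a switch \emph{on} if one of its probes is missed, and \emph{off} otherwise.

Suppose $\ell$ satisfies all edges, and turn on the switches $(w,\ell(w))$. In each chain, only the block for $\ell(v)$ contains switches that are on, with exactly one on each route. Colour a vertex $0$ if it precedes these arcs and $1$ if it follows them. Use the first projection on arcs from $0$ to $0$, the second on arcs from $0$ to $1$, and the third on arcs from $1$ to $1$. These choices agree on shared variables. Indeed, $y_{ab}$ receives $a$ or $b$ according to the colour of $y$, and $z_{ab}$ receives $a$ or $b$ according to whether $z$ is off or on. We obtain a solution missing at most $N=2|U||\Cs|^2$ probes.

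Conversely, consider any solution. If all switches on some path from $s$ to $t$ were off, the polymorphisms along it would satisfy the identities of Fact~\ref{fact:jonsson}, which is impossible. So each chain has a block with a switch on in both routes. That is, for each $e=(u,v)$ there is $\sigma$ such that $(u,\sigma)$ and $(v,h_e(\sigma))$ are on.

Suppose at most $2h|U|$ switches are on. The vertices with more than $8h$ such switches meet at most a quarter of the edges. Choosing a random such switch at each vertex satisfies an expected fraction at least $3/(256h^2)$ of the edges. The reduction is polynomial, so the lemma follows from Fact~\ref{fact:lc} applied with $\varepsilon/2$.
\end{proof}

We use the following observation twice. An endomorphism of a core that fixes all elements but one is the identity, because it is a bijection.

\begin{proof}[Proof of Theorem~\ref{thm:csp}, part 2]
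Let $\Cs$ be the core of $\Bs$, and take a probe instance. Keep $H$ hard. For each probe $z$, add a copy of $\Cs$ with constraints of weight $1$, using $z$ for $b_z$ and $x_a$ for every other $a$. An assignment of finite cost induces an automorphism on the $x_a$. After composing with its inverse, it is a solution. By the observation, it satisfies the copy for $z$ exactly when it does not miss $z$. The optimum is therefore within a constant factor of the least number of missed probes, and Lemma~\ref{lem:probe} applies.
\end{proof}

For TBoxes there is one more difficulty. An ABox cannot choose the weight of a constraint $G(a)$, since the soft inclusions apply equally to all individuals. We simulate larger weights by duplicating individuals.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
Let $\Fr$ be a maximal frame such that the core $\Cs$ of $\Bs_\Fr$ has no NU polymorphism. Take $H$, $Z$, $N$ and $\gamma$ as in Lemma~\ref{lem:probe}. Let $W$ be the number of variables, and put $m=W(|Z|+\gamma N)+1$. Represent each variable $v$ by individuals outside $O$, called its \emph{twins}. There are $m$ twins if $H$ contains $G(v)$. Otherwise there are $W$ twins if $v$ is a probe with target in $G$, and one twin if not. Twins of the first two sorts are \emph{guarded}.

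The ABox contains $\Sigma_\Fr$ with weight $\infty$. For each constraint of $H$ with a relation other than $G$, it contains the corresponding assertion for all choices of twins, also with weight $\infty$. For each probe $z$, it further contains $W$ \emph{tests}. A test consists of assertions of weight $1$ describing $\Cs$ without $G$. It uses a twin of $z$ for $b_z$ and a twin of $x_a$ for every other $a$. No guarded twin is used in two tests. Weights of coinciding assertions are added, so all finite weights are polynomially bounded.

Suppose a solution misses at most $N$ probes. Give each twin the value of its variable. The unguarded twins cost at most $W$ in total, and each missed probe costs $O(W)$. Hence $\val(\A)=O(WN)$.

Conversely, suppose $\val_{\Fr'}(\A)\le\gamma NW$ for some frame $\Fr'$, and fix a witnessing assignment. Then $\Sigma_\Fr\subseteq\Sigma_{\Fr'}$. Since $\gamma NW<m$, every variable $v$ with $G(v)\in H$ has a twin with value in $G$. Selecting such a twin for these variables, and any twin for the others, always satisfies $H$. In particular $\Cs$ maps to $\Bs_{\Fr'}$, so $\Fr\preceq\Fr'$. By maximality, $\Bs_{\Fr'}$ maps to $\Cs$. We may thus assume that the assignment takes values in $\Cs$ and, after applying an automorphism, that one selection maps every $x_a$ to $a$. By the observation, every twin of $x_a$ that could be selected has value $a$.

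Call a test \emph{spoiled} if one of its assertions is violated or one of its guarded twins has a value outside $G$. At most $\gamma NW$ tests are spoiled, so all but at most $\gamma N$ probes have an unspoiled test. Such a test defines an endomorphism of $\Cs$ that fixes every $a\ne b_z$. Its twin of $z$ therefore has value $b_z$. Selecting these twins gives a solution that misses at most $\gamma N$ probes.

The two cases of Lemma~\ref{lem:probe} thus give values of $\val(\A)$ that differ by a factor $\Omega(\gamma)$. By Lemma~\ref{lem:template}, the same holds for the optimal cost. As $\varepsilon$ is arbitrary, the constant factors and the polynomial increase in size do not matter.
\end{proof}

\section{Related Work}

Cost-based semantics were introduced in \cite{BBJ}, building on weighted ABox repairs \cite{BBG} and on soft repairs of databases \cite{CGKLT}. Bienvenu and Mani\`ere \cite{BM} determined their data complexity for logics up to $\mathcal{ALCHIO}$, and found tractable DL-Lite cases when the cost bound is fixed. Both papers study exact reasoning for whole logics. The classification of individual ontologies through CSPs goes back to \cite{LW,BCLW}, and our frames follow their treatment of types and nominals.

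Exact optimization over finite templates is classified by \cite{KKR} together with the CSP dichotomy theorem \cite{Bulatov,Zhuk}. For approximation, the Boolean classification is in \cite{KSTW}, and its cases with near-unanimity have ratio $O(\sqrt{\log n})$ or better \cite{ACMM}. On larger domains, Barto and Kozik \cite{BK} characterized the templates for which almost satisfiable instances can be almost satisfied. Their guarantee gives no subpolynomial ratio, and it also covers Horn clauses, which lie on our hard side.

The closest earlier algorithm is that of Dalmau et al.\ \cite{DKKMMO}. Given an NU polymorphism and an instance in which all but a fraction $\epsilon$ of the constraints can be satisfied, it violates a fraction $O(\epsilon^{1/c})$, for a constant $c$ depending on the template. As an approximation ratio for unweighted instances, this gives $O(n^{1-1/c})$. The closest earlier lower bound is due to Dalmau, Krokhin and Manokaran \cite{DKM}. They used Barto's theorem to show that near-unanimity is necessary for a constant ratio, in a setting where equality is available. Our reduction combines that use of Barto's theorem with the hardness of label cut \cite{ZCTZ}. To our knowledge, the construction of Sections~4.2 and~4.3 is new.

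\section{Conclusion}

We have shown that near-unanimity governs the approximability of the optimal cost for every weighted \ALCIO{} TBox, and of minimum constraint satisfaction over every finite domain. On one side the ratio $2^{O(\sqrt{\log n})}$ is achievable, and on the other the problem is as hard to approximate as label cover.

We do not claim that this ratio is optimal. The natural next question is whether it can always be made polylogarithmic. A constant ratio is not to be expected in general, since the Unique Games Conjecture excludes it for the TBox $\T_2$ of Example~\ref{ex:three} \cite{KKMO}. The degree of our running time depends on the TBox and is large, so efficient versions for restricted TBoxes would be valuable. Finally, number restrictions and functional roles fall outside the translation to finite templates and will need other methods.

\end{document}
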